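\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{assumption}[prop]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\Rn}{\mathcal R_n}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\ent}{ent}

\title{Gaussian fluctuations for disordered domino tilings\\ with general boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

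\begin{document}
\maketitle

\begin{abstract}
\noindent
We study domino tilings of large planar domains in which the dominoes carry independent random weights. We prove that the free energy has Gaussian fluctuations, of the order of the diameter of the domain, for a wide class of weight distributions and under general boundary conditions, including those which create frozen regions. The limiting covariance is the integral along the limit shapes of a kernel which depends only on the law of the weights. The proof combines a surgery on pairs of height functions with a form of the Aizenman--Wehr argument. As an application, we extend the central limit theorem for the Aztec diamond from the exactly solvable Gamma weights to non-solvable weights.
\end{abstract}

\section{Introduction}

The dimer model is a classical solvable model of planar statistical mechanics \cite{Kas}. On the square lattice its configurations are domino tilings. Unlike a spin system, it feels its boundary at volume order: the boundary condition selects a limit shape, which may contain frozen regions, and changes the free energy per unit area \cite{CKP}. When every domino receives an independent random weight, the model becomes a lattice version of a crystal surface on a disordered substrate, or of vortex lines in a planar superconductor \cite{CO,TD}. It is predicted to be glassy at all temperatures \cite{ZLH}. The first random quantity to understand is the free energy $\log Z_n$, where
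$$Z_n=\sum_{\text{tilings }x\text{ of }\Rn}\exp\Big(\sum_{e\in x}\omega_e\Big),$$
$\Rn$ is a region of diameter of order $n$, and the $\omega_e$ are independent. The temperature is absorbed in the weights.

Duits and Van Peski \cite{DVP} recently found a solvable case. Take for $\Rn$ the Aztec diamond of order $n$. Give one horizontal and one vertical type of domino weights $e^{\omega_e}$ with laws $\Gamma(\alpha,1)$ and $\Gamma(\beta,1)$, and give the two other types weight one. Then $Z_n$ is a product of $\binom{n+1}{2}$ independent $\Gamma(\alpha+\beta,1)$ variables, so that
\begin{equation}\label{eq:intro1}
\frac{\log Z_n-\E[\log Z_n]}{n}\ \underset{n\to\infty}{\overset{\mathcal L}{\longrightarrow}}\ \mathrm N(0,v)
\end{equation}
with an explicit $v>0$. This rests on the fact that domino shuffling preserves the independence of Gamma weights, a property which characterises them \cite{DVP}.

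Limit theorems are also known for related models. The papers \cite{BPZ,MT} treat dimers whose weights are constant along rows or columns. For the disordered monomer--dimer model, central limit theorems were proved in \cite{DK,LS} and, for the ground state, in \cite{KR}. The random field Ising model is treated in \cite{Cha}.

These results do not tell whether \eqref{eq:intro1} holds for the Aztec diamond with, say, Gaussian or uniform $\omega_e$, and we know of no published proof for any non-solvable law. Without monomers the influence of the boundary does not die out, and the derivative of $\log Z_n$ in one weight is not a priori a local quantity (see Remark \ref{rk:compare}).

In this paper we prove \eqref{eq:intro1} for all weight laws of finite variance having a continuous positive density on an interval, and for general domains. We also identify the joint limit for several domains and boundary conditions placed in the same environment (Theorem \ref{th:clt}). There is a kernel $\K$, depending only on the law of the weights, such that
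\begin{equation}\label{eq:intro2}
\frac1{n^2}\Cov\big(\log Z_n^j,\log Z_n^l\big)\longrightarrow\int_{D_j\cap D_l}\K\big(\nabla h_j^*(p),\nabla h_l^*(p)\big)\,dp ,
\end{equation}
where $D_j$ is the $j$-th macroscopic domain and $h^*_j$ a corresponding limit shape.

These statements follow from a stability property (Theorem \ref{th:main}): if a deterministic restriction on the tilings costs $o(n^2)$ in mean free energy, then it changes the fluctuations by $o(n)$. To prove it, we show that two samples from nearby environments differ locally along finite loops and at most two infinite lines. This step adapts the use by Sheffield \cite{She} of cluster swapping and of the Burton--Keane argument \cite{BK}. We then show that the remaining lines can be removed from a box at a cost proportional to its perimeter, which lets us run the argument of Aizenman and Wehr \cite{AW} (see \cite{BC} for another version of it for gradient models). We obtain no rate of convergence and no closed formula for $\K$, and we do not treat discrete weights or zero temperature.

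Section \ref{sec:prelim} introduces the model and our tools. The stability theorem is proved in Section \ref{sec:general} and applied to the free energy in Section \ref{sec:appl}. The Appendix contains the patching lemmas and an extension of the variational principle of \cite{CKP} to random weights.

\section{Notations and preliminaries}\label{sec:prelim}

We first recall height functions and describe our surgery (Section \ref{sec:heights}). We then define the model (Section \ref{sec:model}), give a criterion for a small variance (Section \ref{sec:calculus}) and introduce the surface tension (Section \ref{sec:sigma}).

We write $\Lambda_r=[-r,r]^2$, and $E_r$ for the set of edges of $\Z^2$ in $\Lambda_r$ which do not lie on its boundary. Points of $(2\Z)^2$, and translations by them, are called \emph{even}. Relative entropy is denoted by $H(\cdot|\cdot)$. Constants $C$ depend only on the weight laws and on the domains, unless an index indicates otherwise.

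\subsection{Elements on height functions}\label{sec:heights}

Colour the unit cells of $\Z^2$ as a chessboard and identify a domino with the edge which bisects it. A tiling is then a family $x=(x_e)$ with values in $\{0,1\}$. A \emph{height function} is an integer-valued function on the vertices whose increment along an edge $e$ with a black cell on its left is $1-4x_e$. Its residues modulo $4$ are fixed once and for all, with residue $0$ at the origin. We use the following standard facts, for which we refer to \cite{CKP}.

\begin{itemize}
\item[(H1)] Height functions modulo $4\Z$ correspond to tilings. They are stable under maximum and minimum, hence under the median $\med$ of three functions, and under even translations.
\item[(H2)] In a box, $|h(u)-h(v)|\le2\|u-v\|_\infty+1$. Call a function $f$ on $\R^2$ \emph{$2$-Lipschitz} if it is so for the norm $\|\cdot\|_\infty$. Its gradient, or \emph{tilt}, then lies in $\N=\{s:|s|_1\le2\}$, and there is a height function $[f]$ with $|[f]-f|\le5$. We write $[s]$ when $f(v)=s\cdot v$.
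\item[(H3)] There are two horizontal and two vertical types of dominoes. The tiling using only type $i$ (a brickwork) has as its tilt a corner $c_i$ of $\N$, and a horizontal and a vertical type give adjacent corners. If the types occur in proportions $p_i$ in $\Lambda_r$, the average gradient of the height there is $\sum_ip_ic_i+O(1/r)$.
\end{itemize}
We write $\N^\circ$ for the interior of $\N$, and $\N^*$ for $\N^\circ$ together with the four corners.

For a pair of tilings $(x,z)$ with heights $(h,h')$, set
$$y=x+z,\qquad\bar h=(h+h')/2,\qquad g=(h-h')/4.$$
The sum $y$ determines $\bar h$ up to a constant. The duals of the edges where $x_e\ne z_e$ form disjoint simple curves. These are \emph{loops} and, in the whole plane, possibly bi-infinite \emph{lines}. The integer-valued function $g$ jumps by $\pm1$ across each curve. To \emph{reverse} a curve is to exchange $x$ and $z$ along it; this preserves $y$ and changes the sign of the jump. Any finite family of loops can be oriented, by the parity of nesting, so that its contribution to $g$ takes two values.

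\begin{definition}
Let $\delta\in(0,1)$. A pair is \emph{$(\delta,r)$-regular} if there is $s\in r^{-1}\Z^2$ with $|s|_1\le2-\delta$ such that $|\bar h(v)-\bar h(0)-s\cdot v|\le\delta r/100$ on $\Lambda_{3r}$. This is a property of $y$.
\end{definition}

\begin{lemma}[Cutting]\label{lem:cut}
Let $r\ge400/\delta$ and fix real numbers $(\omega_e)$. Let $(x,z)$ be a $(\delta,r)$-regular pair such that $g(0)=0$ and $|g|\le3$ on $\Lambda_{3r}$. One can associate with it a pair $(\tilde x,\tilde z)$ and a set $J\subset E_{3r}\setminus E_r$ with the following properties.
\begin{itemize}
\item[(a)] The two pairs agree outside $J$, and $\sum_{e\in J}(1+|\omega_e|)\le\frac{C}{\delta r}\sum_{e\in E_{3r}}(1+|\omega_e|)$.
\item[(b)] The function $\tilde g$ vanishes wherever $g$ does, and on a circuit of $\Lambda_{3r}$ surrounding $\Lambda_r$.
\item[(c)] For every $L$, at most $Cr^33^L$ sums $y$ lead to a given $\tilde y$ with $|J|\le L$.
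\end{itemize}
\end{lemma}

\begin{proof}
Normalise $h(0)=h'(0)=0$, so that $h$ and $h'$ are within $6$ of $\bar h$ on $\Lambda_{3r}$. For an integer $j$ with $|4j|\le\delta r/4$, let
$$B=\big[v\mapsto s\cdot v+\delta(\|v\|_\infty-2r)\big]+4j,\qquad u=B-\bar h.$$
Then $u\le-\delta r/5\le-80$ on $\Lambda_{3r/2}$, and $u\ge80$ when $5r/2\le\|v\|_\infty\le3r$. Along an edge, $u$ changes by at most $4$. Let $J$ be the set of edges of $E_{3r}$ with both endpoints in $\{|u|\le70\}$. A given edge belongs to $J$ for at most $36$ of the at least $\delta r/10$ values of $j$. We can therefore choose $j$ so that the inequality in (a) holds.

For $k\in\{h,h'\}$, let $\tilde k=\med(k-20,B,k)$ on $\Lambda_{3r}$ and $\tilde k=k$ outside. We have
$$\tilde k=k\ \text{ if }u\ge6,\qquad\tilde k=k-20\ \text{ if }u\le-26,\qquad\tilde k=B\ \text{ if }-14\le u\le-6.$$
So $\tilde k$ is a height function, and both endpoints of a modified edge lie in $\{|u|\le30\}$. This proves (a).

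Clearly $h(v)=h'(v)$ implies $\tilde h(v)=\tilde h'(v)$. Moreover, every path which crosses the annulus by nearest-neighbour or diagonal steps meets $\{-14\le u\le-6\}$. By planar duality this set contains a circuit around $\Lambda_r$, which proves (b).

Finally, $\tilde u=B-(\tilde h+\tilde h')/2$ is determined by $(\tilde y,s,j)$, because $\tilde h(0)=\tilde h'(0)=-20$. It satisfies $u\le\tilde u\le u+20$. Hence $y$ and $\tilde y$ differ only on the edges inside $\{|\tilde u|\le50\}$, and these edges belong to $J$. There are at most $Cr^3$ choices of $(s,j)$, so (c) follows.
\end{proof}

\subsection{The disordered model}\label{sec:model}

\begin{assumption}\label{ass}
The weights $\omega_e$ are independent, have finite variance, and have a law which depends only on the type of $e$. Each of the four laws is either a point mass, or has a density which is continuous and positive on an open interval and zero outside it. At least one horizontal type and one vertical type have a density.
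\end{assumption}

\noindent This assumption is in force throughout the paper.

\begin{definition}\label{def:bp}
A \emph{boundary problem} consists of:
\begin{itemize}
\item[(i)] a Jordan domain $D$ with piecewise smooth boundary, and a $2$-Lipschitz function $h_0$ with $\nabla h_0\in\N^\circ$ a.e.\ in $D$;
\item[(ii)] unions of cells $\Rn$, each bounded by a simple closed curve, such that $\Rn\triangle nD$ lies within distance $o(n)$ of $n\partial D$;
\item[(iii)] height functions $\eta_n$ on $\Rn$ with $\max_{\partial\Rn}|\eta_n-nh_0(\cdot/n)|=o(n)$.
\end{itemize}
Let $\Omega_n$ be the set of height functions on $\Rn$ equal to $\eta_n$ on $\partial\Rn$. We set
$$Z_n=\sum_{x\in\Omega_n}e^{\la\omega,x\ra},\qquad P_n(x)=\frac{e^{\la\omega,x\ra}}{Z_n},$$
where $\la\omega,x\ra=\sum_e\omega_ex_e$ runs over the non-boundary edges. A $2$-Lipschitz function equal to $h_0$ outside $D$ is called \emph{admissible}.
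\end{definition}

If no domino of $\eta_n$ crosses $\partial\Rn$, then $\Omega_n$ is the set of tilings of $\Rn$. The condition on $\nabla h_0$ only asks that the boundary heights have one non-extremal extension. The limit shape itself may be partly frozen.

We write $Z(B;\xi)$ for the partition function of a box $B$ with the boundary heights of $\xi$. We say that a height function \emph{contains a copy of $(\Lambda_R,\xi)$} on an even translate $B$ of $\Lambda_R$ if its dominoes in $B$ are the translates of those of $\xi$. Suppose that $f\in\Omega_n$ contains such copies on boxes $B_k$ with disjoint interiors. The elements of $\Omega_n$ which agree with $f$ outside these interiors have a partition function $Z_n'\le Z_n$ given by
\begin{equation}\label{eq:decouple}
\log Z_n'=\sum_k\log Z(B_k;f)+\text{(sum of the weights of the remaining dominoes of $f$)}.
\end{equation}
All the terms are independent. The mean and the variance of the last one are bounded in absolute value by $C$ times the number of remaining dominoes.

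\subsection{Elements of calculus in the disorder}\label{sec:calculus}

Fix $t\in(0,1)$ and reveal each edge independently with probability $t$. Let $\mathcal G_t$ be generated by the set of revealed edges and by their weights. Fix a type with density $\rho$ and distribution function $F$, and a function $\zeta\in C_c^\infty(0,1)$. The function $\varphi=\zeta(F)/\rho$ is continuous with compact support.

\begin{definition}
A \emph{predictable direction} is a field $a_e=b_e\varphi(\omega_e)$, where the $b_e\in\{-1,0,1\}$ are $\mathcal G_t$-measurable and vanish unless $e$ is a hidden edge of the chosen type. The coefficients $b_e$ may depend on $n$, but $t$, $\zeta$ and the type may not.
\end{definition}

\begin{lemma}\label{lem:var}
Let $G_n$ be smooth functions of $O(n^2)$ weights, with $|\partial_eG_n|\le1$. Then $\Var G_n=O(n^2)$. If moreover $\sum_e\E[a_e\,\partial_eG_n]=o(n^2)$ for every predictable direction, then $\Var G_n=o(n^2)$.
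\end{lemma}

\begin{proof}
For a hidden edge $e$, let $\Delta_e^t(w)=\E[G_n|\mathcal G_t,\omega_e=w]-\E[G_n|\mathcal G_t]$. Reveal the weights in the order of independent uniform marks. The orthogonality of martingale increments gives
$$\Var G_n=\int_0^1\sum_e\E\big[\Delta_e^t(\omega_e)^2\,\big|\,e\text{ hidden}\big]\,dt.$$
Each $\Delta_e^t$ is centered and $1$-Lipschitz, so the integrand is $O(n^2)$. It suffices to show that it is $o(n^2)$ for fixed $t$, one type with a density at a time.

The centered $1$-Lipschitz functions form a compact subset of $L^2(\rho)$, by the Arzel\`a--Ascoli theorem and dominated convergence. The functions $\zeta'(F)$, with $\zeta\in C_c^\infty(0,1)$, form a dense subspace of the centered functions, and so contain an orthonormal basis of them. By compactness, expansions in this basis converge uniformly. It is therefore enough to show that, for each $\zeta$, the sum over hidden edges of $\E|\la\Delta_e^t,\zeta'(F)\ra_{L^2(\rho)}|$ is $o(n^2)$. An integration by parts gives
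$$\la\Delta_e^t,\zeta'(F)\ra_{L^2(\rho)}=-\E[\varphi(\omega_e)\,\partial_eG_n\,|\,\mathcal G_t].$$
Take for $b_e$ the sign of this conditional expectation and apply the hypothesis.
\end{proof}

We shall move weights in a predictable direction by means of the maps
$$T_\theta(w)=F^{-1}\big(F(w)+\theta\zeta(F(w))\big),\qquad|\theta|\text{ small}.$$
Uniformly in $w$, we have $T_\theta(w)=w+\theta\varphi(w)+o(\theta)$. The image of $\rho$ by $T_\theta$ is $\ell_\theta\rho$, where $\ell_\theta(T_\theta w)=(1+\theta\zeta'(F(w)))^{-1}$. In particular $\ell_\theta$ is continuous and $\ell_\theta=1+O(\theta)$.

\subsection{Surface tension and local limits}\label{sec:sigma}

Let $e_R(\xi)=(2R)^{-2}\,\E[\log Z(\Lambda_R;\xi)]$, which is bounded. We say that $\xi$ is \emph{$(s,\eps)$-flat at scale $R$} if $|\xi(v)-\xi(0)-s\cdot v|\le\eps R$ on $\Lambda_{2R}$. For $s\in\N$, set
$$\sigma(s)=\lim_{\eps\downarrow0}\ \limsup_{R\to\infty}\ \max\{e_R(\xi):\ \xi\text{ is $(s,\eps)$-flat at scale }R\}.$$

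Suppose that we are given random elements of $\Omega_n$, together with other fields such as $\omega$ and $b$. Choose a uniform even point $o$ of $\Rn$ and translate everything by $-o$. A \emph{local limit} is a subsequential limit in law of the translated fields, jointly with $U=\lim o/n$. It is invariant under even translations, which leave $U$ fixed, and $U$ is uniform in $D$. By the ergodic theorem and (H2), a tiling in a local limit has a \emph{tilt}: an invariant random variable $S\in\N$ such that
$$\max_{v\in\Lambda_r}|h(v)-h(0)-S\cdot v|=o(r)\quad\text{a.s.}$$
When $S$ is a corner, (H3) and stationarity force the tiling to be the corresponding brickwork.

The next statement is proved in the Appendix.

\begin{prop}\label{prop:var}
\begin{itemize}
\item[(i)] The function $\sigma$ is continuous and concave on $\N$, and $e_R([s])\to\sigma(s)$ for $s\in\N^\circ$.
\item[(ii)] We have $n^{-2}\E[\log Z_n]\to\mathcal F:=\max_h\int_D\sigma(\nabla h)$, the maximum being over admissible functions. Every maximiser, called a \emph{limit shape}, has its tilt in $\N^*$ a.e.\ in $D$.
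\item[(iii)] Let $\nu_n$ be random probability measures on $\Omega_n^2$ with $\E[H(\nu_n|P_n\otimes P_n)]=o(n^2)$. In any local limit of a sample of $\nu_n$, both tilings have their tilt in $\N^*$. Moreover, for each $R$, given the weights and the pair outside $E_R$, every completion in $E_R$ has positive probability.
\end{itemize}
\end{prop}

\section{Main results}

Section \ref{sec:general} compares the fluctuations of the model with those of a restricted model. In Section \ref{sec:appl} we choose restrictions of the form \eqref{eq:decouple} and deduce the limit theorem.

\subsection{The general result}\label{sec:general}

\begin{theorem}\label{th:main}
Fix a boundary problem and $\gamma>0$. There is $\eps>0$ such that, for any non-empty deterministic sets $\Omega_n'\subset\Omega_n$ with partition functions $Z'_n$,
$$\limsup_n\frac1{n^2}\E\Big[\log\frac{Z_n}{Z_n'}\Big]\le\eps\quad\Longrightarrow\quad\limsup_n\frac1{n^2}\Var\Big(\log\frac{Z_n}{Z_n'}\Big)\le\gamma.$$
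\end{theorem}

\begin{proof}
Otherwise, a diagonal extraction gives a subsequence and sets $\Omega_n'$ for which $G_n=\log(Z_n/Z'_n)$ satisfies $\E[G_n]=o(n^2)$ and $\Var G_n\ge\gamma n^2$. We fix a predictable direction $a$ and prove that $\sum_e\E[a_e\partial_eG_n]=o(n^2)$. This contradicts Lemma \ref{lem:var}.

\medskip\noindent\textbf{Step 1: two nearby Gibbs measures.}
Let $\nu_n=P_n(\cdot\,|\,\Omega_n')$. Then $H(\nu_n|P_n)=G_n$ and $\partial_eG_n=P_n(x_e)-\nu_n(x_e)$, where $P(f)$ denotes an integral. Set $\eps_n=(n^{-2}\E[G_n])^{1/2}+1/n$, and let $P_n^a$ be the Gibbs measure with weights $\omega+\eps_na$. The entropy inequality and the convexity of $\log Z_n$ give
$$\eps_n\nu_n(\la a,x\ra)\le G_n+\log P_n\big(e^{\eps_n\la a,x\ra}\big)\le G_n+\eps_nP_n^a(\la a,x\ra).$$
Sample $(x,z)$ from $Q=P_n\otimes P_n^a$. We obtain
$$-\sum_e\E[a_e\partial_eG_n]\le\E\la a,z-x\ra+o(n^2).$$
Since $-a$ is also a predictable direction, it suffices to prove that $\limsup n^{-2}\E\la a,z-x\ra\le0$. Pass to a subsequence which realises this upper limit and along which $(\omega,b,x,z)$ has a local limit. The upper limit equals $|D|\kappa$, where, in the local limit,
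$$\kappa=\lim_{r\to\infty}\E[m_r(z)-m_r(x)],\qquad m_r(x)=(2r)^{-2}\sum_{e\in E_r}a_ex_e.$$
We have to show that $\kappa\le0$.

\medskip\noindent\textbf{Step 2: there are at most two lines.}
Let $S$ be the tilt of $\bar h$ in the local limit. We claim that, almost surely,
\begin{equation}\label{eq:dich}
\text{either }x=z,\text{ or }S\in\N^\circ\text{ and the pair $(x,z)$ has at most two lines.}
\end{equation}
In $\Rn$, reverse each loop of $(x,z)$ independently with probability $1/2$, and call the result $(x',z')$. We include it in the local limit. This operation preserves $y$ and leaves $P_n\otimes P_n$ invariant. The law of $(x',z')$ therefore has relative entropy at most $H(P_n^a|P_n)\le C\eps_nn^2$ with respect to $P_n\otimes P_n$, and Proposition \ref{prop:var}(iii) applies to it.

Given $y$, the increment $g'(v)-g'(0)$ is a sum of at most $|v|_1$ independent signs. So $g'$ has tilt zero, $x'$ has tilt $S$, and $S\in\N^*$. If $S$ is a corner, it is an extreme point of $\N$. Then $x$ and $z$ both have tilt $S$, and they are the same brickwork.

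Suppose that, with positive probability, $S\in\N^\circ$ and there are at least three lines. Then, for some $\delta$ and $r\ge400/\delta$, the following event has positive probability: the pair is $(\delta,r)$-regular and three lines cross edges of $\Lambda_r$. This event depends only on $y$. In $\Rn$, given $y$, the function $g'$ is two-valued on $\Lambda_{3r}$ with probability at least $2^{-Cr^2}$. This bound passes to the local limit, first when tested against cylinder events of $y$ and then against all events. So with positive probability, in addition, $g'$ is two-valued on $\Lambda_{3r}$. On this event normalise $g'(0)=0$ and apply Lemma \ref{lem:cut} to $(x',z')$.

Call an edge \emph{open} if the two tilings agree on it. Each side of a line is bordered by an infinite connected chain of open edges, on which $g'$ is constant. Each of our three lines has a side where $g'=0$. By Lemma \ref{lem:cut}(b), these three chains remain open after the surgery and are joined by an open circuit. The six tails of the lines divide the exterior of a large box into six sectors, and open paths outside the box cannot pass from one sector to another. Each sector is bordered by two tails, so the six tails of the chains occupy at least three sectors. The modified pair thus has an open cluster with at least three ends.

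By Proposition \ref{prop:var}(iii), the pair $(x',z')$ itself has such a cluster with positive probability. This is impossible, since in a stationary bond percolation on $\Z^2$ every cluster has at most two ends \cite{BK,BLPS} (a random shift makes the law invariant under all of $\Z^2$). This proves \eqref{eq:dich}.

\medskip\noindent\textbf{Step 3: the cost of removing the lines from a box.}
Fix $\delta$, $r\ge400/\delta$ and $r'>3r$. We work in $\Rn$ translated by $-o$, on the event that $\Lambda_{r'}$ lies in this region, whose probability tends to one. Call \emph{data} the values of $x$ and $z$ outside $E_{r'}$. Let $M=100(1+\max_e\E|\omega_e|)$, and let $\mathcal A$ be the event that
\begin{itemize}
\item the pair is $(\delta,r)$-regular and $\sum_{e\in E_{3r}}|\omega_e|\le Mr^2$;
\item some pair with the same sum and the same data has $|g-g(0)|\le3$ on $\Lambda_{3r}$.
\end{itemize}
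We claim that, for $n$ large and every linear form $V$ supported on $E_r$,
\begin{equation}\label{eq:cost}
\log Q\big(e^{V(x)}\big)\ge Q(V(x))+\tfrac12Q\big((V(z)-V(x))\mathbf 1_{\mathcal A}\big)-C_\delta r.
\end{equation}

Fix the data. The pairs with a given sum $y$ are obtained from one of them by reversing some of the $N(y)$ loops which cross only edges of $E_{r'}$. As soon as $\eps_n\|\varphi\|_\infty|E_{r'}|\le1$, each of these pairs has a $Q$-weight proportional to $e^{\la\omega,y\ra}$, up to a factor between $e^{-1}$ and $e$.

Define a Markov kernel $\Pi$ as follows. Outside $\mathcal A$ it is the identity. On $\mathcal A$, choose a pair as in the second condition, by a rule depending only on $y$ and on the data. Apply Lemma \ref{lem:cut} to it, and output a uniform pair with sum $\tilde y$ and the same data. Since loops are disjoint, $|N(y)-N(\tilde y)|\le2|J|$. By Lemma \ref{lem:cut}(a), we have $\sum_{e\in J}(1+|\omega_e|)\le C_\delta r$. Hence the $Q$-probability of $y$ is at most $e^{C_\delta r}$ times that of $\tilde y$. By Lemma \ref{lem:cut}(c), at most $e^{C_\delta r}$ sums lead to $\tilde y$. Enlarging $C_\delta$, we get $Q\Pi\le e^{C_\delta r}Q$ pointwise, and Jensen's inequality yields
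$$\log Q\big(e^{V(x)}\big)\ge(Q\Pi)(V(x))-C_\delta r.$$
After the surgery, every curve crossing an edge of $E_r$ is enclosed by the circuit of Lemma \ref{lem:cut}(b). It is thus a loop with a uniform orientation. So on $\mathcal A$ the output has mean $y_e/2$ at each $e\in E_r$, and \eqref{eq:cost} follows.

We also record that $\mathcal A$ is likely in the local limit. Suppose that there are at most two lines. When $r'$ is large, the finitely many loops crossing edges of $\Lambda_{3r}$ lie inside $\Lambda_{r'}$. Orienting them by parity makes the oscillation of $g$ on $\Lambda_{3r}$ at most $3$. Together with \eqref{eq:dich}, the definition of $S$ and the law of large numbers, this gives
\begin{equation}\label{eq:Alikely}
\lim_{\delta\to0}\ \limsup_{r\to\infty}\ \limsup_{r'\to\infty}\ \mathbb P(\mathcal A^c,\ x\ne z)=0.
\end{equation}

\medskip\noindent\textbf{Step 4: shifting the weights in the box.}
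Fix $\lambda>0$ and let $\theta=\lambda/r$. Put $\omega_e'=T_{\theta b_e}(\omega_e)$ if $e\in E_r$ and $b_e\neq0$, and $\omega'_e=\omega_e$ otherwise. Since $b$ is predictable, the law of $(b,\omega')$ has density
$$L_r=\prod_{e\in E_r}\ell_{\theta b_e}(\omega_e)$$
with respect to that of $(b,\omega)$. Moreover $\E[L_r^2]\le(1+C_\zeta\theta^2)^{|E_r|}$ is bounded in $r$.

Take $V(x)=\la\omega'-\omega,x\ra$ in \eqref{eq:cost}. The left-hand side is $\log Z_n(\omega')-\log Z_n(\omega)$. By convexity, it is at most the mean of $V$ under the Gibbs measure with weights $\omega'$. On $E_r$ we have, uniformly,
$$\omega'_e-\omega_e=\theta b_e\varphi(\omega_e)+o(\theta)=\theta b_e\varphi(\omega'_e)+o(\theta).$$
Take expectations, change variables from $\omega'$ to $\omega$, and divide by $\theta(2r)^2=4\lambda r$. We find
\begin{equation}\label{eq:AW}
\tfrac12\E\big[(m_r(z)-m_r(x))\mathbf 1_{\mathcal A}\big]\le\E\big[m_r(x)(L_r-1)\big]+\frac{C_\delta}{\lambda}+o(1),
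\end{equation}
where $o(1)$ tends to zero as $r\to\infty$, uniformly in $n$ and $r'$. The integrands are bounded, local and almost surely continuous. So \eqref{eq:AW} also holds in the local limit, where we work from now on.

By the ergodic theorem, $m_r(x)$ converges in $L^2$. On the other hand, $L_r$ converges to $1$ weakly in $L^2$. Indeed, let $\Psi$ be a bounded continuous function of $(b_e,\omega_e)$ for $e$ in a finite set $E'\subset E_r$. By predictability, in $\Rn$ and hence in the limit,
$$\E[\Psi L_r]=\E\Big[\Psi\prod_{e\in E'}\ell_{\theta b_e}(\omega_e)\Big],$$
and this tends to $\E[\Psi]$. Such functions are dense among the square-integrable functions of $(b,\omega)$. Since $L_r$ is a function of $(b,\omega)$ which is bounded in $L^2$, weak convergence follows. Consequently $\E[m_r(x)(L_r-1)]\to0$.

In \eqref{eq:AW}, let successively $r'\to\infty$, $r\to\infty$, $\lambda\to\infty$ and $\delta\to0$. By \eqref{eq:Alikely}, we get $\kappa\le0$.
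\end{proof}

\begin{remark}\label{rk:compare}
Let us compare with the closest work. The proof in \cite{DVP} rests on an exact product formula and gives a rate, but it is tied to Gamma weights and to the Aztec diamond. In \cite{LS}, disagreement paths are stopped by monomers, so that correlations decay exponentially and Stein's method applies. Pure dimers have no such mechanism, and Theorem \ref{th:main} asserts no decay of correlations. In \cite{AW}, any two boundary conditions of a box of side $r$ give free energies within $O(r)$ of each other. For tilings the difference can be of order $r^2$, and Steps 2 and 3 supply the substitute \eqref{eq:cost}.
\end{remark}

\subsection{Application to the free energy}\label{sec:appl}

\subsubsection{Overview of our results}

\begin{theorem}\label{th:clt}
There is a bounded, continuous, positive semidefinite kernel $\K$ on $\N^*\times\N^*$, depending only on the laws of the weights, with the following property. Consider finitely many boundary problems in the same environment, with domains $D_j$, partition functions $Z_n^j$ and arbitrary limit shapes $h_j^*$. Then
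$$\Big(\frac{\log Z_n^j-\E[\log Z_n^j]}{n}\Big)_j\ \underset{n\to\infty}{\overset{\mathcal L}{\longrightarrow}}\ \mathrm N(0,\Sigma),\qquad\Sigma_{jl}=\int_{D_j\cap D_l}\K(\nabla h_j^*,\nabla h_l^*).$$
The covariance matrices converge as well, and $\Sigma_{jj}>0$.
\end{theorem}

\begin{corollary}
For the Aztec diamond of order $n$ and any weights satisfying Assumption \ref{ass}, the convergence \eqref{eq:intro1} holds with $v=\lim n^{-2}\Var(\log Z_n)>0$.
\end{corollary}

\begin{proof}
Place the diamonds so that the cells along the north-east side have a fixed colour. Then $D=\{|p|_1<1\}$ and, up to sign and to a constant, the limiting boundary height is $|p_2|-|p_1|$. On $\partial D$ it equals $p_2^2-p_1^2$, whose gradient has $\ell^1$ norm $2|p|_1<2$ in $D$. A $2$-Lipschitz extension of this function from $\bar D$ to $\R^2$ serves as $h_0$.
\end{proof}

This covers the weights in \eqref{eq:intro1}. It also covers independent Gaussian, exponential or uniform energies at every positive temperature.

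\subsubsection{Proof of the limit theorem}

We use the following elementary fact. Suppose that a sequence of random vectors is approximated in $L^2$, with an arbitrarily small upper limit of the error, by sequences which converge to centered Gaussian laws together with their covariances. Then the sequence itself converges in this sense, and its limiting covariance is the limit of theirs.

\begin{proof}[Proof of Theorem \ref{th:clt}]
\textbf{Step 1: boxes with planar boundary heights.}
For $s\in\N^\circ$, let $Y_n^s=\log Z(\Lambda_n;[s])$. This is the free energy of a boundary problem with $D=(-1,1)^2$ and $h_0(p)=s\cdot p$.

Fix finitely many tilts $s_j\in\N^\circ$. By Lemma \ref{lem:insert}(a), for every $R$ we can insert copies of $(\Lambda_R,[s_j])$ into $[s_j]$, on a grid of mesh $2R'$ common to all $j$, with $R'-R$ bounded. By Proposition \ref{prop:var}(i), the restriction \eqref{eq:decouple} loses at most $\eps_Rn^2+o(n^2)$ in mean, where $\eps_R\to0$. The remaining dominoes contribute a variance $O(n^2/R)$ for large $n$. Theorem \ref{th:main} now shows that the centered vector $n^{-1}(Y_n^{s_j}-\E[Y_n^{s_j}])_j$ is approximated in $L^2$, as $R\to\infty$, by normalised sums of i.i.d.\ vectors with finite variance. It therefore has a Gaussian limit, and we may define
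$$\K(s,s')=\lim_n(2n)^{-2}\Cov(Y_n^s,Y_n^{s'}),\qquad d(s,s')^2=\lim_n(2n)^{-2}\Var(Y_n^s-Y_n^{s'}).$$
The kernel $\K$ is positive semidefinite. It is bounded, by the first part of Lemma \ref{lem:var}, and $|\K(s,s'')-\K(s',s'')|\le Cd(s,s')$.

\medskip\noindent\textbf{Step 2: continuity of the kernel.}
Fix $s_0\in\N^\circ$ and $\gamma>0$, and let $m=\lfloor(1-\gamma)n\rfloor$. If $s$ is close enough to $s_0$, Lemma \ref{lem:patch} modifies $[s_0]$ inside $\Lambda_n$ so that it equals $[s]$ on $\Lambda_m$. The corresponding restriction loses at most $C(\gamma+|\sigma(s)-\sigma(s_0)|)n^2+o(n^2)$ in mean. Apply Theorem \ref{th:main} to the fixed problem $(\Lambda_n,[s_0])$. It shows that $\limsup n^{-2}\Var(Y_n^{s_0}-Y_m^s)$ is arbitrarily small if $\gamma$ is small and $s$ is close to $s_0$. This includes $s=s_0$. The triangle inequality gives $d(s,s_0)\to0$ as $s\to s_0$.

Now let $c$ be a corner. By (H3), every tiling counted in $Y_n^s$ differs from the brickwork of tilt $c$ on at most $C|s-c|n^2+O(n)$ edges. Hence
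$$\sum_e|\partial_e(Y_n^s-Y_n^{s'})|\le C(|s-c|+|s'-c|)n^2+O(n).$$
Lemma \ref{lem:var}, applied along sequences $s,s'\to c$ with $n$ growing fast enough, gives $d(s,s')\to0$. So $\K$ extends continuously to $\N^*\times\N^*$.

\medskip\noindent\textbf{Step 3: general domains.}
Fix $\eta,\gamma>0$ and let $h_j=(1-\eta)h_j^*+\eta h_{0,j}$. This function is admissible, its tilt is in $\N^\circ$ a.e.\ in $D_j$, and by concavity $\int_{D_j}\sigma(\nabla h_j)\ge\mathcal F_j-C\eta$.

By Vitali's covering theorem, we can cover all but an area $\gamma$ of $\bigcup_jD_j$ by finitely many disjoint small squares $\mathsf Q_i$, with centres $p_i$, such that:
\begin{itemize}
\item each square is either disjoint from $D_j$, or contained in $D_j$ and $\gamma$-good for $h_j$ in the sense of Lemma \ref{lem:insert}(b);
\item the averages of $\sigma(\nabla h_j)$ and $\K(\nabla h_j,\nabla h_l)$ over $\mathsf Q_i$, when defined, are within $\gamma$ of their values at $p_i$.
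\end{itemize}
Lemma \ref{lem:insert}(b) gives boxes $B_i$ of area $((1-\gamma)^2|\mathsf Q_i|+o(1))n^2$. For each $j$, it also gives an element of the $j$-th configuration space with planar pattern $[\nabla h_j(p_i)]$ in $B_i$ whenever $\mathsf Q_i\subset D_j$. Let $X_n^j$ be the sum of the box terms in \eqref{eq:decouple}.

By Proposition \ref{prop:var}, this restriction loses at most $C(\eta+\gamma)n^2+o(n^2)$ in mean. The remaining dominoes have variance at most $C\gamma n^2+o(n^2)$. By Theorem \ref{th:main}, $\limsup n^{-2}\Var(\log Z_n^j-X_n^j)$ tends to zero with $\eta+\gamma$.

Different boxes are independent. So, by Step 1, $n^{-1}(X_n^j-\E[X_n^j])_j$ converges to a centered Gaussian vector whose covariance is within $C\gamma$ of
$$\int_{D_j\cap D_l}\K(\nabla h_j,\nabla h_l).$$
Since $\nabla h_j^*\in\N^*$ a.e., Step 2 and dominated convergence show that this integral tends to $\Sigma_{jl}$ as $\eta\to0$. The convergence in the theorem follows.

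\medskip\noindent\textbf{Step 4: the variance is positive.}
Choose a horizontal and a vertical type having densities, with corners $c$ and $c'$. By (H3), the proportion of dominoes of these two types in any element of $\Omega_n$ is
$$\frac12+\frac{(c+c')\cdot\bar s}8+o(1),$$
where $\bar s\in\N^\circ$ is the average of $\nabla h_0$ over $D$. This proportion is bounded away from zero. For an edge $e$ of one of these types, an integration by parts gives
$$\Cov(\log Z_n,\omega_e)=\E[\tau(\omega_e)P_n(x_e)],\qquad\tau(w)=\frac1{\rho(w)}\int_w^\infty(w'-\E[\omega_e])\rho(w')\,dw'.$$
Since $\tau(\omega_e)>0$ almost surely, and $\E[\tau P_n(x_e)]\ge\eps\,(\E[P_n(x_e)]-\mathbb P(\tau<\eps))$ for every $\eps>0$, these covariances add up to at least a positive constant times $n^2$. Bessel's inequality and the Cauchy--Schwarz inequality then give $\liminf n^{-2}\Var(\log Z_n)>0$.
\end{proof}

\noindent\textbf{Conclusion.} The Gaussian fluctuations of the Gamma-disordered Aztec diamond depend neither on its integrability nor on its shape. At the scale $n$, the free energy of a disordered domino tiling is a sum of independent local contributions, each governed by the tilt of the limit shape. A rate of convergence would require quantitative forms of \eqref{eq:dich} and of the ergodic theorem used in \eqref{eq:AW}; we leave this open.

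\section{Appendix}

The arguments of this section follow those of \cite{CKP}, with a concentration estimate added to handle the disorder.

\subsection{Patching estimates}

\begin{lemma}\label{lem:patch}
Let $\ell$ be affine with gradient $s$, where $|s|_1\le2-\delta$. Let $h,h'$ be height functions within $A$ of $\ell$ on $\Lambda_L$. If $L'\le L-1-(2A+10)/\delta$, there is a height function equal to $h'$ on $\Lambda_{L'}$ and to $h$ outside the interior of $\Lambda_L$.
\end{lemma}

\begin{proof}
Let $B^\pm=[\ell\pm\psi]$, with $\psi(v)=\delta(L-1-\|v\|_\infty)-A-5$. On the two outer layers of $\Lambda_L$ we have $B^+\le h\le B^-$. On $\Lambda_{L'}$ we have $B^-\le h'\le B^+$. Take $\med(h\wedge B^-,\,h',\,h\vee B^+)$ in $\Lambda_L$ and $h$ outside.
\end{proof}

\begin{lemma}\label{lem:insert}
\begin{itemize}
\item[(a)] Let $|s|_1\le2-\delta$. Suppose that $\xi$ is within $A\ge5$ of an affine function of gradient $s$ on $\Lambda_{R'}$, where $R'\ge R+1+(2A+18)/\delta$. Then $[s]$ can be modified inside any of the boxes $2R'k+\Lambda_{R'}$, $k\in\Z^2$, so as to contain a copy of $(\Lambda_R,\xi)$ at the centre of each of them.
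\item[(b)] Let $h$ be admissible and $\gamma\in(0,1)$. Call a square $p+[-l,l]^2\subset D$ \emph{$\gamma$-good} if $h$ is differentiable at $p$, $\delta:=2-|\nabla h(p)|_1>0$, and $h$ is within $\gamma\delta l/4$ of its tangent plane on the square. Take finitely many disjoint $\gamma$-good squares, with centres $p_i$ and half-sides $l_i$, and let $m_i=\lfloor(1-\gamma)l_in\rfloor$. For $n$ large, some element of $\Omega_n$ contains, for each $i$, a copy of $(\Lambda_{m_i},[\nabla h(p_i)])$ centered at an even point nearest to $np_i$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) After an even translation and the addition of a multiple of $4$, $\xi$ is within $A+4$ of $v\mapsto s\cdot v$ on the box in question. Apply Lemma \ref{lem:patch} in each box.

(b) Let $k_n=[nh(\cdot/n)]$. Let $t_n=o(n)$ be a multiple of $4$ which bounds $|\eta_n-k_n|$ on $\partial\Rn$. Then $\med(k_n-t_n,\eta_n,k_n+t_n)$ belongs to $\Omega_n$ and is within $o(n)$ of $nh(\cdot/n)$. Apply Lemma \ref{lem:patch} in each dilated square, with $A=\gamma\delta l_in/4+o(n)$.
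\end{proof}

If $\nabla h\in\N^\circ$ a.e.\ in $D$, then for almost every $p\in D$ all small enough squares centered at $p$ are $\gamma$-good.

\subsection{Proof of Proposition \ref{prop:var}}

We use the following result of \cite[Sections 1 and 4]{CKP}. If $\xi$ is $(s,\eps)$-flat at scale $R$, the logarithm of the number of tilings counted in $Z(\Lambda_R;\xi)$, divided by $(2R)^2$, tends to $\ent(s)$ when $R\to\infty$ and then $\eps\to0$. Here
$$\ent(s)=\frac1{2\pi}\sum_{i=1}^4\mathrm L(\pi p_i),\qquad\mathrm L(w)=-\int_0^w\log|2\sin w'|\,dw'.$$
The probability vector $p$ is determined by $\sum_ip_ic_i=s$ and by the condition that the product of the $\sin(\pi p_i)$ is the same over the horizontal types as over the vertical types. The function $\ent$ is non-negative and vanishes on $\partial\N$.

\medskip\noindent\textbf{Step 1: concentration.}
Truncating the weights at level $M$ changes all energies in $\Lambda_R$ by at most a common random variable of mean $CR^2/M$. For truncated weights, the bounded differences inequality shows that $\log Z(\Lambda_R;\xi)$ and the energy of a fixed tiling are sub-Gaussian with variance proxy $CM^2R^2$. Hence, for any $N$ variables $W_i$ of either kind,
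\begin{equation}\label{eq:max}
\E\Big[\max_{i\le N}|W_i-\E[W_i]|\Big]\le CMR\sqrt{\log(2N)}+CR^2/M.
\end{equation}
There are at most $2^{8R}$ boundary conditions on $\Lambda_R$, so
\begin{equation}\label{eq:conc}
\E\Big[\max_\xi\big|\log Z(\Lambda_R;\xi)-(2R)^2e_R(\xi)\big|\Big]=o(R^2).
\end{equation}

\medskip\noindent\textbf{Step 2: lower bound.}
By definition, $\sigma$ is bounded and upper semicontinuous, and $\limsup e_R([s])\le\sigma(s)$. Let $|s|_1\le2-\delta$ and let $\eps$ be small. There are arbitrarily large $R_0$ and $(s,\eps)$-flat functions $\xi$ at scale $R_0$ with $e_{R_0}(\xi)\ge\sigma(s)-\eps$. Insert copies of $(\Lambda_{R_0},\xi)$ into $[s]$ by Lemma \ref{lem:insert}(a). Then \eqref{eq:decouple} gives $\liminf e_R([s])\ge\sigma(s)-C\eps/\delta$. Thus $e_R([s])\to\sigma(s)$ on $\N^\circ$.

Let $h$ be admissible with tilt in $\N^\circ$ a.e.\ in $D$. By Vitali's theorem, we can cover most of $D$ by small $\gamma$-good squares centered at Lebesgue points of $\sigma(\nabla h)$. Lemma \ref{lem:insert}(b) and \eqref{eq:decouple} give, as $\gamma\to0$,
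\begin{equation}\label{eq:lower}
\liminf_nn^{-2}\,\E[\log Z_n]\ge\int_D\sigma(\nabla h).
\end{equation}

\medskip\noindent\textbf{Step 3: properties of $\sigma$.}
Let $s=\alpha s_1+(1-\alpha)s_2$ with $s_1,s_2\in\N^\circ$. Take a continuous function $h_0$ with gradients $s_1$ and $s_2$ on alternating parallel stripes, in proportions $\alpha$ and $1-\alpha$. If the stripes are thin, $[nh_0(\cdot/n)]$ is $(s,\eps)$-flat at scale $n$. Applying \eqref{eq:lower} to this boundary condition on $\Lambda_n$, with $h=h_0$, shows that $\sigma$ is concave on $\N^\circ$.

Now let $s\in\partial\N$. There is a unique probability vector $q$ with $\sum_iq_ic_i=s$, and any probability vector $p$ with $\sum_ip_ic_i=s'$ satisfies $|p-q|\le C|s-s'|$. Let $\mu(s)=\frac12\sum_iq_i\mu_i$, where $\mu_i$ is the mean weight of type $i$. By (H3), a tiling with $(s',\eps)$-flat boundary heights has mean energy per unit area $\mu(s)+O(|s-s'|+\eps+1/R)$. Jensen's inequality gives
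$$\sigma(s')\ge\mu(s)+\ent(s')-C|s-s'|.$$
Since $\ent(s)=0$, the bound \eqref{eq:max}, applied to the energies of the individual tilings, gives $\sigma(s)\le\mu(s)$. Therefore
\begin{equation}\label{eq:boundary}
\sigma(s')\ge\sigma(s)+\ent(s')-C|s-s'|,\qquad s\in\partial\N,\ s'\in\N.
\end{equation}
With upper semicontinuity, this shows that $\sigma$ is continuous at the boundary. It is thus continuous and concave on $\N$, which completes (i). Applying \eqref{eq:lower} to $(1-\eta)h+\eta h_0$ and letting $\eta\to0$, we also get $\liminf n^{-2}\E[\log Z_n]\ge\mathcal F$, where for the moment $\mathcal F$ is a supremum.

Suppose that $s\in\N\setminus\N^*$ and $s_0\in\N^\circ$. At the tilt $(1-\eta)s+\eta s_0$, two of the $p_i$ have a sum of exact order $\eta$. The two others stay away from $0$ and $1$ and have sum $1-O(\eta)$. Since $\mathrm L(\pi-w)=-\mathrm L(w)$, and $\mathrm L(w)\sim w\log(1/w)$ at $0$, we deduce from \eqref{eq:boundary} that
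\begin{equation}\label{eq:steep}
\frac{\sigma((1-\eta)s+\eta s_0)-\sigma(s)}{\eta}\ \underset{\eta\downarrow0}{\longrightarrow}\ +\infty.
\end{equation}

\medskip\noindent\textbf{Step 4: upper bound.}
Let $\nu_n$ be random probability measures on $\Omega_n$ with $\E[H(\nu_n|P_n)]=o(n^2)$. Consider a local limit of a sample $x$ of $\nu_n$, with tilt $S$. We have
$$\log Z_n=H(\nu_n|P_n)+\nu_n(\la\omega,x\ra)+\text{entropy}(\nu_n).$$
Take a grid of even translates of $\Lambda_R$, and condition on the edges which are not interior to a grid box contained in $\Rn$. By the Gibbs variational principle in each box, the last two terms add up to at most
$$\sum_B\nu_n\big(\log Z(B;x)\big)+\sum_{e\text{ conditioned}}(|\omega_e|+\log2).$$
Take expectations, use \eqref{eq:conc} and average over the even shifts of the grid. Along our subsequence,
$$\limsup_nn^{-2}\,\E[\log Z_n]\le|D|\,\E[e_R(x)]+o_R(1).$$
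Almost surely $\limsup_Re_R(x)\le\sigma(S)$. Fatou's lemma and Step 3 therefore give
\begin{equation}\label{eq:upper}
\mathcal F\le\limsup_nn^{-2}\,\E[\log Z_n]\le|D|\,\E[\sigma(S)].
\end{equation}

After a further extraction, the rescaled mean heights converge to an admissible function $h$. A summation by parts against a test function of $U$ shows that $\E[S|U]=\nabla h(U)$. By Jensen's inequality, $|D|\,\E[\sigma(S)]\le\int_D\sigma(\nabla h)\le\mathcal F$. Taking $\nu_n=P_n$ proves the convergence in (ii), and shows that the supremum is attained.

Jensen's inequality for the admissible function $(1-\eta)h+\eta h_0$, combined with \eqref{eq:upper}, gives
$$\E\Big[\frac{\sigma((1-\eta)S+\eta\nabla h_0(U))-\sigma(S)}{\eta}\Big]\le0.$$
By concavity the integrand is bounded below, uniformly in $\eta$. So Fatou's lemma and \eqref{eq:steep} force $S\in\N^*$ almost surely. Applied to the marginals of a measure on $\Omega_n^2$, this is the first claim of (iii). The same argument with $S=\nabla h^*(U)$, for a maximiser $h^*$, completes (ii).

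\medskip\noindent\textbf{Step 5: positivity of local modifications.}
Let $\nu_n$ be as in (iii), and take again a grid of even translates of $\Lambda_R$. Under $P_n\otimes P_n$, the interiors of the grid boxes contained in $\Rn$ are independent given the other edges, and each has its product Gibbs law. By the chain rule, the expected conditional relative entropies of the boxes add up to at most $\E[H(\nu_n|P_n\otimes P_n)]=o(n^2)$. Average over the shifts of the grid and use Pinsker's inequality. In the local limit, the law of the pair on $E_R$, given the weights and its values on $\partial\Lambda_R$, is then the product Gibbs law. This holds for every $R$, and the Gibbs kernels are consistent. Hence it remains true given the whole pair outside $E_R$. The Gibbs law charges every completion, which ends the proof of (iii). \qed

\end{document}
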